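# Positive elements of surface group algebras need not be sums of squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** The group algebra of every closed hyperbolic surface group contains an element that is positive semidefinite in all unitary representations but is not a sum of hermitian squares. This disproves a conjecture of Netzer and Thom in every genus $g\ge2$.

## 1. Introduction

Let $G$ be a group. Call $f=f^*\in M_n(\mathbb CG)$ *positive* if $\pi(f)\succeq0$ for every unitary representation $\pi$. Call it a *sum of squares* if it is a finite sum $\sum p_j^*p_j$ with $p_j\in(\mathbb CG)^{1\times n}$. Savchuk and Schmüdgen [SS, Problem 5] asked for which groups every positive element of $\mathbb CG$ is a sum of squares. The main known results are these.

* It holds for free groups, also with matrix coefficients (McCullough [Mc]; Schmüdgen, see [NT]), and for virtually free groups. Jindal, Klep, Levenson and McCullough [JKLM] recently obtained sharp degree bounds for free products of free and finite groups.
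* It holds for $\mathbb Z^2$ (Scheiderer [S2]), also with matrix coefficients (Dritschel, Klep, McCullough and Volčič [DKMV]).
* It fails for $\mathbb Z^3$ (Scheiderer [S1]) and for products of two nonabelian free groups (Mehta, Slofstra and Zhao [MSZ]).

Netzer and Thom [NT] conjectured that it holds for surface groups. For these groups positivity can be tested in finite-dimensional unitary representations, because their full $C^*$-algebras are residually finite-dimensional (Lubotzky and Shalom [LS]). To our knowledge no case of genus at least two had been decided.

**Theorem A.** *Let $G$ contain the fundamental group of a closed hyperbolic surface. Then there is a positive element $a\in\mathbb RG$ that is not a sum of squares in $\mathbb CG$.*

Since $a+\epsilon$ is a sum of squares for every $\epsilon>0$ [NT], the cone of sums of squares is not closed. So no finite level of the semidefinite hierarchy certifies $a\succeq0$.

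**Corollary B.** *Consider the property that every positive element of $\mathbb CG$ is a sum of squares.*

1. *For $G=\pi_1(\Sigma)$, with $\Sigma$ a closed surface, it holds if and only if $\chi(\Sigma)\ge0$.*
2. *For a finitely generated Fuchsian group, it holds if and only if the group is not cocompact.*
3. *For $\langle x_1,\dots,x_n\mid x_j^2,\ [x_j,x_{j+1}]\ (j\in\mathbb Z/n)\rangle$, $n\ge4$, it holds if and only if $n=4$.*

**Method.** We start from the idea behind Nelson's matrix Nullstellensatz [Ne]. One regards rows as elements of a free left module and tests them on pairs consisting of a representation and a vector. These pairs are built from finite-dimensional truncations of a quotient module. A pair on which $\sum p_j^*p_j$ vanishes forces all the $p_j$ into a submodule.

Over a free algebra, chip spaces confine such arguments to a fixed finite-dimensional space. Over a surface group we construct a positive $f$ that admits infinitely many such tests, using representations with indefinite forms. They force the $p_j$ to vanish along a whole curve of non-unitary representations. But $f$ vanishes only to first order on that curve. This last type of contradiction is familiar from the commutative theory; compare [S1].

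The positivity of $f$ comes from the Eichler–Shimura isomorphism in weight three. The example is not numerically explicit: it involves generic parameters, a finite Blaschke product and a large constant.

Sesquilinear forms are linear in the first variable. We write $\mathbb D$ for the open unit disc, $\mathbb T$ for the unit circle with normalized measure, and $[a,b]=aba^{-1}b^{-1}$ for group elements.

## 2. Cochains

Let $\Gamma=\langle S\mid r\rangle$, where $S=\{a_1,b_1,\dots,a_g,b_g\}$ and $r=\prod_n[a_n,b_n]$. Let $F$ be the free group on $S$, and let $E$ be a $\Gamma$-module.

Each $x\in E^S$ extends uniquely to a map $x:F\to E$ with $x(\gamma\gamma')=x(\gamma)+\gamma x(\gamma')$. Put
$$(du)_s=su-u,\qquad Dx=x(r).$$
The complex $E\xrightarrow{d}E^S\xrightarrow{D}E$ computes $H^*(\Gamma,E)$. Since $H^2(\Gamma,\mathbb Z\Gamma)=\mathbb Z$, the Fox derivatives of $r$ generate the augmentation ideal as a right ideal. Thus for each $\gamma\in\Gamma$ there are $e_s\in\mathbb Z\Gamma$, independent of $E$, such that
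$$D\big((e_su)_{s\in S}\big)=\gamma u-u.\tag{1}$$

Put $c_n=[a_n,b_n]$ and define a bar chain of $F$ by
$$\sum_j\varepsilon_j[\gamma_j|\gamma_j']=\sum_{n=1}^g\big([c_n|b_na_n]+[b_n|a_n]-[a_n|b_n]\big)-\sum_{n=2}^g[c_1\cdots c_{n-1}|c_n].$$
By telescoping, every function $\Theta$ from $F$ to an abelian group satisfies
$$\sum_j\varepsilon_j\big(\Theta(\gamma_j)+\Theta(\gamma_j')-\Theta(\gamma_j\gamma_j')\big)=\Theta(r).\tag{2}$$
Every biadditive function $\Theta$ on $F\times F$ satisfies
$$\sum_j\varepsilon_j\Theta(\gamma_j,\gamma_j')=\sum_n\big(\Theta(b_n,a_n)-\Theta(a_n,b_n)\big).\tag{3}$$

Given an invariant sesquilinear form $[\cdot,\cdot]$ on $E$, define
$$B(x,y)=\sum_j\varepsilon_j\,[x(\gamma_j),\gamma_jy(\gamma_j')],\qquad Q(x)=\operatorname{Re}B(x,x).$$
On cocycles, $B$ is the cup product evaluated on a fundamental class. Applying (2) to $\Theta(\gamma)=[u,y(\gamma)]$ and to $\Theta(\gamma)=[x(\gamma),\gamma u]$ gives
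$$B(du,y)=[u,Dy],\qquad B(x,du)=-[Dx,u].\tag{4}$$
In particular $B(du,du)=0$.

## 3. A rational family of representations

Let $\Omega=\pm\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\otimes I_2$. The sign will be fixed in Lemma 2. We construct a surface group $\Gamma$ and a representation
$$\rho_z=\rho^0_z\otimes\tau_z:\Gamma\to GL_4(\mathbb C(z))$$
without poles on $\mathbb T$. For $z\in\mathbb T$, the factor $\rho_z^0$ will be Fuchsian and $\tau_z$ will be unitary.

We use the functions
$$k(z)=\frac{z}{(2-z)(2z-1)},\qquad m(z)=2i(z-z^{-1})k(z).$$
On $\mathbb T$ both are real, with $k=|2-z|^{-2}\ge1/9$ and $|m|\le4k$. Also $k(0)=0$, $k'(0)=-1/2$ and $m(0)=i$.

### The Fuchsian factor

For $\lambda\ne0,\pm1$ and $p\ne0$, put $q=\sqrt2/(\lambda-\lambda^{-1})$ and
$$\mathsf A=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad \mathsf B=\begin{pmatrix}p&q\\q&(1+q^2)/p\end{pmatrix}.$$
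Then $\operatorname{tr}[\mathsf A,\mathsf B]=2-q^2(\lambda-\lambda^{-1})^2=0$, so $[\mathsf A,\mathsf B]^2=-I$. We obtain $SL_2$-representations of
$$\Delta=\langle a,b\mid [a,b]^4=1,\ [a,b]^2\text{ central}\rangle.$$

Suppose $\lambda>1$ and $p=\sqrt{1+q^2}$. Then $\mathsf A,\mathsf B$ are hyperbolic translations with perpendicular axes. The hyperbolic sines of their half translation lengths have product $\cos(\pi/4)$. So they pair the opposite sides of a quadrilateral with four angles $\pi/4$. By Poincaré's polygon theorem, this representation embeds $\Delta$ as a cocompact lattice in $SL_2(\mathbb R)$.

At $(\lambda,p)=(i,1/\sqrt2)$ the image is finite, because $\mathsf A^2=\mathsf B^4=-I$ and $\mathsf{ABA}^{-1}=\mathsf B^{-1}$. By Selberg's lemma, the kernel of this finite representation contains a torsion-free subgroup $\Gamma$ of finite index. It is a closed orientable surface group. Passing to a further subgroup, we assume that its genus is $g\ge9$.

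The discrete faithful representations form a union of components of $\operatorname{Hom}(\Gamma,PSL_2(\mathbb R))$ [G2]. Hence every pair $\lambda>1$, $p>0$ gives such a representation of $\Gamma$.

Let $\rho_z^0$ be the representation of $\Gamma$ with
$$\lambda=m(z^2)+14k(z^2),\qquad p=1/\sqrt2 .$$
On $\mathbb T$ we have $\lambda\ge10/9$, so $\rho^0_z$ is Fuchsian there. The function $\lambda$ is even and $\lambda(0)=i$. Therefore $\rho_z^0(\gamma)=I+O(z^2)$ for every $\gamma\in\Gamma$.

### The unitary factor

Let $\kappa(Y)=(1+iY)(1-iY)^{-1}$. In terms of the matrix units of $M_2(\mathbb C)$, set
$$(X_1,X_2,X_3,X_4)=(E_{11},E_{12},E_{21},E_{22}),\qquad(\nu_1,\nu_2,\nu_3,\nu_4)=(1,1,-1,-1).$$
The function
$$Y_n(z)=\tfrac12(X_n+X_n^*)+\tfrac{m(z)}{2i}(X_n-X_n^*)$$
is hermitian on $\mathbb T$, and $Y_n(0)=X_n$. For $0<|\mu|<1$, the function
$$k_\mu(z)=\frac{z^2}{(1-\bar\mu z^2)(z^2-\mu)}$$
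is real on $\mathbb T$. Define
$$\begin{aligned}
&\tau(a_n)=\kappa(kY_n),\qquad \tau(b_n)=\kappa(\nu_nkmY_n)&&(1\le n\le4),\\
&\tau(a_5)=\kappa(k)I_2,\qquad\ \tau(a_6)=\kappa(km)I_2,\\
&\tau(a_n)=\chi_nI_2,\qquad\quad\ \chi_n=\kappa(k_{\mu_n})&&(n=7,8,9),
\end{aligned}$$
and send all other generators to $I_2$. Each $\tau(a_n)$ commutes with $\tau(b_n)$. So $\tau$ is a representation of $\Gamma$, and it is unitary on $\mathbb T$.

Write $\sigma_n(z)=\operatorname{tr}\rho_z^0(a_n)$.

**Lemma 1.** *The parameters $\mu_7,\mu_8,\mu_9$ can be chosen so that for each $\zeta\in\overline{\mathbb D}\setminus\{0\}$, some $n\in\{7,8,9\}$ has both of these properties:*

* *$\chi_n(\zeta)\notin\{0,\infty\}$;*
* *either $\sigma_n$ has a pole at $\zeta$, or $1-\chi_n(\zeta)\sigma_n(\zeta)w+\chi_n(\zeta)^2w^2$ has no root $w\in\mathbb T$.*

*Proof.* For $\zeta\in\mathbb T$ every $n$ works, since $|\chi_n(\zeta)|=1$ and $\rho^0_\zeta(a_n)$ is hyperbolic.

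Fix $\zeta\in\mathbb D\setminus\{0\}$ and $n$. If $n$ fails, then $|\chi_n(\zeta)|$ lies in a finite subset of $[0,\infty]$ that does not depend on $\mu_n$. So $1/k_{\mu_n}(\zeta)$ lies in a finite union of circles, lines and points.

The map $\mu\mapsto1/k_\mu(\zeta)$ is a real polynomial map and is a local diffeomorphism at $\mu=\zeta^2$. Hence the failing values of $\mu_n$ form a set of dimension at most one.

The set of $(\zeta,\mu_7,\mu_8,\mu_9)$ for which all three indices fail is therefore semialgebraic of dimension at most $2+3=5$. It cannot project onto the six-dimensional parameter space. ∎

Fix such parameters. On $\mathbb T$ we have $\rho_z(\gamma)^*\Omega\rho_z(\gamma)=\Omega$. At the origin,
$$\rho_z(\gamma)=I+z\xi(\gamma)+O(z^2),$$
where $\xi:\Gamma\to M_4(\mathbb C)$ is additive. Its nonzero values on generators are
$$\xi(a_n)=-iI_2\otimes X_n,\quad \xi(b_n)=\nu_nI_2\otimes X_n\quad(n\le4),\qquad \xi(a_5)=-iI,\quad\xi(a_6)=I.$$
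These commute with $\Omega$. The identity $\rho_z^{-1}=\Omega^{-1}\rho_{1/\bar z}^*\Omega$ therefore gives, at infinity,
$$\rho_z(\gamma)^{-1}=I+z^{-1}\xi(\gamma)^*+O(z^{-2}).\tag{5}$$

Define
$$\Phi(T)=\sum_n\big(\xi(a_n)^*T\xi(b_n)-\xi(b_n)^*T\xi(a_n)\big).$$
For $U\in M_2(\mathbb C)$ we get
$$\Phi(I_2\otimes U)=2i\,I_2\otimes\sum_{n\le4}\nu_nX_n^*UX_n=2i(U_{11}-U_{22})I.$$
In particular,
$$\Phi(I_2\otimes E_{11})=2iI,\qquad\Phi(I)=0.\tag{6}$$
The first identity will be used at $z=0$ to prove positivity. The second will be used at $z=\infty$ to exclude sums of squares.

## 4. Two uniform estimates

In this section $\pi$ ranges over the finite-dimensional unitary representations of $\Gamma$, and $H$ is the space of $\pi$. **All constants are independent of $\pi$.** For the module $\rho_z\otimes\pi$, write $d_z,D_z$ for the differentials. For $z\in\mathbb T$, write $Q_z$ for the quadratic form associated with $[u,v]=\langle\Omega u,v\rangle$.

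**Lemma 2.** *For one choice of the sign of $\Omega$, there are $c_0,C>0$ such that*
$$Q_z(x)+C\|D_zx\|^2+C\|d_z^*x\|^2\ge c_0\|x\|^2\tag{7}$$
*for all $z\in\mathbb T$, all $\pi$ and all $x\in(\mathbb C^4\otimes H)^S$.*

*Proof.* First fix $z$. The module is $\rho_z^0\otimes\pi'$, where $\pi'=\tau_z\otimes\pi$ is unitary on a space $H'$.

Fix $\gamma\ne1$. Since $\rho^0_z(\gamma)$ is hyperbolic, $\gamma-1$ is invertible on this module, with inverse bounded independently of $\pi$. Hence $d_z$ is uniformly bounded below. By (1), $D_z$ has a uniformly bounded right inverse. Thus $H^0=H^2=0$ and $\dim H^1=(4g-4)\dim H'$.

We recall the weight three Eichler–Shimura isomorphism [Sh, Ch. 8]. Let $\Gamma$ act on the upper half-plane through $\rho_z^0$, with quotient $\Sigma$. Consider the equivariant closed forms
$$\omega=\binom w1\otimes h_1(w)\,dw+\binom{\bar w}1\otimes h_2(w)\,d\bar w,$$
where $h_1$ is holomorphic and $h_2$ is antiholomorphic, both with values in $H'$. The periods $x_\omega(\gamma)=\int_i^{\gamma i}\omega$ form a cocycle. Computing the cup product by the wedge product gives
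$$Q_z(x_\omega)=\pm4\int_\Sigma\big(\|h_1\|^2+\|h_2\|^2\big)\operatorname{Im}w\;dA(w).\tag{8}$$
Here $dA$ is Euclidean area, and the sign is independent of $\pi$ and $\omega$. Indeed, the mixed terms vanish. The two remaining terms have the same sign, because exchanging $w$ and $\bar w$ preserves $(\bar w-w)\,dw\wedge d\bar w$.

By (4) and (8), the map $\omega\mapsto[x_\omega]\in H^1$ is injective. The weight three line bundle has degree $3(g-1)$. By Riemann–Roch, each of $h_1,h_2$ ranges over a space of dimension at least $(2g-2)\dim H'$. So the map is bijective.

The mean value inequality bounds $h_1,h_2$ on the finitely many segments from $i$ to $si$, $s\in S$. It shows that $\|x_\omega\|^2$ is at most a constant times the integral in (8). Consequently, for some $c_0>0$,
$$\pm Q_z(x)\ge c_0\operatorname{dist}(x,\operatorname{im}d_z)^2\qquad(x\in\ker D_z).$$

Decompose a general $x$ orthogonally as $x_0+x_1+x_2$, with $x_0\in\ker D_z\ominus\operatorname{im}d_z$, $x_1\in\operatorname{im}d_z$ and $x_2\perp\ker D_z$. Then $\|x_1\|\le C\|d_z^*x\|$ and $\|x_2\|\le C\|D_zx\|$. Since $Q_z$ is uniformly bounded, (7) follows at the point $z$, with $\pm Q_z$ in place of $Q_z$.

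The forms in (7) are norm continuous in $z$, uniformly in $\pi$. So the inequality persists near $z$, with $c_0/2$ in place of $c_0$. Both signs cannot work at one point, since $H^1\ne0$. Connectedness and compactness of $\mathbb T$ finish the proof. ∎

Let $\mathcal C$ be the $C^*$-algebra of bounded families $(T_\pi)$ with $T_\pi\in\operatorname{End}(\mathbb C^4\otimes H)$. Then $d_z=(\rho_z(s)\otimes s-1)_{s\in S}$ is a rational column over $\mathcal C$. Let $\mathcal B$ be the Banach algebra of continuous maps $\overline{\mathbb D}\to\mathcal C$ that are holomorphic in $\mathbb D$.

**Lemma 3.** *There are a finite Blaschke product $\theta$ and a row $R$ over $\mathcal B$ such that $R(z)d_z=\theta(z)I$ on $\mathbb T$.*

*Proof.* We use Allan's localization argument [Al]. Let $J$ be the set of $b\in\mathcal B$ such that $\theta(z)b(z)=R(z)d_z$ on $\mathbb T$ for some such $\theta$ and $R$. This is a left ideal. It contains every $b\in\mathcal B$ of the form $R'(z)d_z$ with $R'$ rational and without poles on $\mathbb T$.

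Suppose $J$ lies in a maximal left ideal $J'$. Multiplication by $z$ is an endomorphism of the simple Banach module $\mathcal B/J'$. By Schur's lemma it equals a scalar $\zeta\in\overline{\mathbb D}$. Since $J'$ is closed, it contains every function vanishing at $\zeta$. So no $b\in J$ has $b(\zeta)$ invertible. It therefore suffices to produce such a $b$ for every $\zeta\in\overline{\mathbb D}$.

*Case $\zeta\ne0$.* Choose $n$ by Lemma 1. Suppressing identity factors,
$$\big(\chi_n\rho^0_z(a_n)^{-1}\otimes a_n-1\big)\big(\rho_z(a_n)\otimes a_n-1\big)=1-\chi_n\sigma_na_n+\chi_n^2a_n^2.$$
Multiply by a scalar polynomial that clears the poles in $\mathbb D$. Choose its order at $\zeta$ to be the pole order of $\sigma_n$ there, or zero if there is no pole. The result lies in $J$. Its value at $\zeta$ is invertible by Lemma 1, because $a_n$ is unitary in $\mathcal C$.

*Case $\zeta=0$.* Write $d_z=\delta_0+z\delta_1+O(z^2)$. Here $\delta_0$ is the differential of the module $I_4\otimes\pi$, and $(\delta_1w)_s=(\xi(s)\otimes\pi(s))w$. For $w_0,w_1\in\mathbb C^4\otimes H$ put
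$$e=\|\delta_0w_0\|+\|\delta_1w_0+\delta_0w_1\|.$$
We claim that $\|w_0\|\le Ce$.

Let $x=\delta_0w_1$. Each fixed $\gamma$ moves $w_0$ by $O(e)$, so $x(\gamma)=-\xi(\gamma)w_0+O(e)$. The form $\langle T\cdot,\cdot\rangle$ with $T=I_2\otimes E_{11}$ is invariant under $I_4\otimes\pi$. For this form, (4), (3) and (6) give
$$0=B(x,x)=\langle\Phi(T)w_0,w_0\rangle+O(e\|w_0\|+e^2)=2i\|w_0\|^2+O(e\|w_0\|+e^2).$$
This proves the claim.

For each $\pi$, the map $(\delta_0w_0,\ \delta_1w_0+\delta_0w_1)\mapsto w_0$ is thus well defined and uniformly bounded. Extend it by zero on the orthogonal complement of its domain. We obtain rows $R_1,R_0$ over $\mathcal C$ with
$$R_0\delta_0=0,\qquad R_1\delta_0+R_0\delta_1=I.$$
Then $z^{-1}(R_0+zR_1)d_z$ is regular at $0$, with value $I$. Clearing its other poles gives the required $b$. ∎

## 5. The element $f$ and its positivity

Multiply $\theta$ and $R$ by a further Blaschke product so that $\theta\rho(\gamma)^{\pm1}$ is holomorphic on $\overline{\mathbb D}$ for each of the finitely many $\gamma$ occurring in $D$.

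Let $\mathcal L=L^2(\mathbb T,\mathbb C^4)$. Write $\mathcal H_+$ for the Hardy space, with whatever coefficient space is in use, and $\mathcal H_-$ for its orthogonal complement. Let $P$ and $P_-$ be the corresponding projections. Let $\Pi$ be the projection onto $\mathcal H_+\ominus\theta^2\mathcal H_+$, a finite-dimensional space of rational functions.

The $*$-algebra $\mathcal A=\mathbb B(\mathcal L)\otimes\mathbb C\Gamma$ is a $\Gamma$-module under left multiplication by $\rho(\gamma)\otimes\gamma$. It has the invariant $\mathcal A$-valued form $[A,A']=A'^*\Omega A$. The identities (4) hold for this form as well. For $\Lambda>0$ define
$$\mathsf X_s=P\big(\rho(s)\otimes s-1\big),\qquad f=\operatorname{Re}B(\mathsf X,\mathsf X)+\Lambda\sum_{s\in S}\mathsf X_s^*\Pi\mathsf X_s\in\mathcal A,$$
where $\operatorname{Re}A=(A+A^*)/2$.

**Lemma 4.** *There is a finite-dimensional space $V\subset\mathcal L$ of rational functions such that $f\in\operatorname{End}(V)\otimes\mathbb C\Gamma$, operators being extended by zero on $V^\perp$.*

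*Proof.* The commutator of $P$ with multiplication by a rational function without poles on $\mathbb T$ has finite rank. Hence, modulo elements with finite-rank coefficients,
$$B(\mathsf X,\mathsf X)\equiv P\,B(d1,d1)=0.$$
So the finitely many nonzero coefficients $f_\gamma$ of $f$ have finite rank. They preserve the dense subspace of rational functions, so their ranges lie in it. Let $V$ be the sum of these ranges. Since $f_\gamma^*=f_{\gamma^{-1}}$, each $f_\gamma$ vanishes on $V^\perp$. ∎

Thus $f$ is a hermitian matrix over $\mathbb C\Gamma$.

A *hermitian representation* will mean a finite-dimensional representation $(\pi,H)$ preserving a hermitian form $(\cdot,\cdot)$, possibly indefinite. Give $\mathcal L\otimes H$ the product hermitian form, the action $\rho\otimes\pi$, and the invariant form $[u,v]=(\Omega u,v)$. Evaluating $f$ at $\pi$ gives
$$(fu,u)=Q(Pdu)+\Lambda(\Pi du,\Pi du),\qquad u\in\mathcal L\otimes H.\tag{9}$$

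**Proposition 5.** *For large $\Lambda$, the element $f$ is positive.*

*Proof.* By [LS] it suffices to treat finite-dimensional unitary $\pi$. Put $x=Pdu$. We show that $Q(x)\ge-C\|\Pi x\|^2$, with $C$ independent of $\pi$ and $u$.

On $\mathbb T$ we have $\rho^*=\Omega\rho^{-1}\Omega^{-1}$. So our choice of $\theta$ gives
$$D\mathcal H_+\subset\bar\theta\mathcal H_+,\qquad D\mathcal H_-\subset\theta\mathcal H_-.$$
Since $Ddu=0$, we have $Dx=-DP_-du\in\theta\mathcal H_-$. On the other hand, $D(x-\Pi x)$ lies in $\theta\mathcal H_+$ and is therefore orthogonal to $Dx$. Hence
$$\|Dx\|\le\|D\Pi x\|\le C\|\Pi x\|.\tag{10}$$

Decompose $x=dv+h$ pointwise on $\mathbb T$, with $d_z^*h(z)=0$. Both $v$ and $h$ are in $L^2$, since $d_z$ is continuous and injective on $\mathbb T$. Also $Dh=Dx$. Integrating (7) and using (10) gives
$$Q(h)\ge c_0\|h\|^2-C\|\Pi x\|^2.\tag{11}$$
By (4), and because $\bar\theta Dx\in\mathcal H_-$,
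$$|Q(x)-Q(h)|\le2\big|[v,Dx]\big|\le2\|P_-(\bar\theta v)\|\,\|Dx\|.\tag{12}$$

Lemma 3 gives $\bar\theta v=R\,\bar\theta^2dv=R\,\bar\theta^2(x-h)$. Since $R$ is holomorphic in the disc, $P_-R=P_-RP_-$. Therefore
$$\|P_-(\bar\theta v)\|\le C\big(\|P_-(\bar\theta^2x)\|+\|h\|\big)=C\big(\|\Pi x\|+\|h\|\big).\tag{13}$$
Combining (10)–(13),
$$Q(x)\ge c_0\|h\|^2-C\|h\|\,\|\Pi x\|-C\|\Pi x\|^2\ge-C'\|\Pi x\|^2.$$
Any $\Lambda\ge C'$ works. ∎

## 6. The element $f$ is not a sum of squares

Let $\mathcal R$ be the space of rational rows $\ell\in\mathbb C(z)^{1\times4}$ without poles on $\mathbb T$. Such a row defines a functional $\ell(u)=\int_{\mathbb T}\ell(z)u(z)$ on $\mathcal L$.

Suppose, for a contradiction, that $f$ is a sum of squares in $\operatorname{End}(V)\otimes\mathbb C\Gamma$. Since $V$ consists of rational functions, we can write
$$f=\sum_jp_j^*p_j,\qquad p_j=\sum_\gamma\ell_{j,\gamma}\otimes\gamma,\qquad\ell_{j,\gamma}\in\mathcal R,$$
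with finite sums. This identity is algebraic. So in every hermitian representation,
$$(fu,u)=\sum_j(p_ju,p_ju).\tag{14}$$
Make $\mathcal R$ a left $\Gamma$-module by $\gamma\cdot\ell=\ell\rho(\gamma)^{-1}$. The image of $p_j$ in this module is
$$\hat p_j=\sum_\gamma\ell_{j,\gamma}\,\rho(\gamma)^{-1}\in\mathcal R.$$

### 6.1. Dilating truncated modules

Put $t=1/z$ and $L=t^{-e}\mathbb C[[t]]^{1\times4}$, where $e$ is an integer. By (5), the same formula makes $L$ a $\Gamma$-module, with
$$\gamma\cdot\ell=\ell\big(I+t\xi(\gamma)^*+O(t^2)\big).$$
For $N\ge1$ let
$$M=L/t^{N+1}L,\qquad M_0=t^NL/t^{N+1}L,\qquad M'=L/t^NL.$$
Give these spaces the inner products for which the monomial bases are orthonormal. The group acts trivially on $M_0$.

**Lemma 6.** *There are a hermitian representation $H$ and an equivariant surjection $\psi:H\to M$ such that $(h,h')=\langle\psi h,\psi h'\rangle$ for all $h,h'\in\psi^{-1}(M_0)$.*

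*Proof.* We first construct a representation of $F$ and then correct the relator. The obstruction is a cup product, as in the deformation theory of [G1].

Write $M=M_0\oplus M'$ as vector spaces, so that
$$\gamma(y,w)=\big(y+c(\gamma)w,\ A(\gamma)w\big).$$
Let $H=M'\oplus M_0\oplus M'$, with the hermitian form whose quadratic form is $2\operatorname{Re}\langle x,w\rangle+\|y\|^2$. Put $\psi(x,y,w)=(y,w)$. The required identity on $\psi^{-1}(M_0)=\{w=0\}$ is clear.

For $s\in S$, with $A=A(s)$ and $c=c(s)$, define
$$\pi(s)(x,y,w)=\Big((A^*)^{-1}\big(x-c^*y-\tfrac12c^*cw\big),\ y+cw,\ Aw\Big).$$
Expanding the form shows that $\pi(s)$ is an isometry. We get a representation of $F$ for which $\psi$ is equivariant.

The isometries of $H$ that induce the identity on $M$ are exactly the maps
$$n(Z)(x,y,w)=(x+Zw,y,w),\qquad Z^*=-Z.$$
Regard $Z$ as an element of the space $\mathcal F$ of sesquilinear forms on $M'$, with its natural $\Gamma$-action. Then $\pi(\gamma)n(Z)\pi(\gamma)^{-1}=n(\gamma Z)$.

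We have $\pi(r)=n(Z)$ for some $Z$. Replacing each $\pi(s)$ by $n(Z_s)\pi(s)$ changes $Z$ to $Z+D((Z_s)_s)$. By (1), and by taking skew-hermitian parts, it is enough to prove
$$Z\in\mathcal F_0:=\operatorname{span}\{\gamma\phi-\phi:\gamma\in\Gamma,\ \phi\in\mathcal F\}.$$
Let $W=t^{N-1}L/t^NL$, the kernel of $t$ on $M'$.

*Every form vanishing on $W\times W$ lies in $\mathcal F_0$.* Define commuting nilpotent operators on $\mathcal F$ by $t_1\phi=\phi(t\cdot,\cdot)$ and $t_2\phi=\phi(\cdot,t\cdot)$. They commute with $\Gamma$, so they preserve $\mathcal F_0$. Put $\mathfrak m=(t_1,t_2)$. The forms vanishing on $W\times W$ are exactly the elements of $\mathfrak m\mathcal F$.

The elements $a_5$ and $a_6$ act on $M'$ as $1+it+O(t^2)$ and $1+t+O(t^2)$. Hence
$$a_5^{-1}\phi-\phi\equiv i(t_1-t_2)\phi,\qquad a_6^{-1}\phi-\phi\equiv(t_1+t_2)\phi\pmod{\mathfrak m^2\mathcal F}.$$
Thus $\mathfrak m\mathcal F\subset\mathcal F_0+\mathfrak m^2\mathcal F$. Iterating gives $\mathfrak m\mathcal F\subset\mathcal F_0$.

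*The form $Z$ vanishes on $W\times W$.* The subspace $\{w\in W\}$ of $H$ is $F$-invariant. Its quotient by its radical is $W\oplus M_0\oplus W$. On this quotient $s$ acts by
$$\begin{pmatrix}1&-c_s^*&-\frac12c_s^*c_s\\0&1&c_s\\0&0&1\end{pmatrix},\qquad c_sw=w\,\xi(s)^*,$$
where $W$ and $M_0$ are identified with $\mathbb C^{1\times4}$. The commutator of the matrices for $a_n$ and $b_n$ differs from the identity only in the upper right entry, which is $c_{b_n}^*c_{a_n}-c_{a_n}^*c_{b_n}$. Summing over $n$ and using (6),
$$\langle Zw,w'\rangle=w\,\Phi(I)\,w'^*=0\qquad(w,w'\in W).$$
So $Z\in\mathcal F_0$, and the corrected representation factors through $\Gamma$. ∎

**Proposition 7.** *Every $\hat p_j$ is zero.*

*Proof.* Let $\mathcal R_0\subset\mathcal R$ consist of the rows that are holomorphic on $\{|z|\ge1\}\cup\{\infty\}$. Choose a finite Blaschke product $\vartheta$ such that $\mathcal R_1=\vartheta\mathcal R_0$ contains all $\ell_{j,\gamma}$ and all $\mathcal R_0\rho(s)$, $s\in S$. Note that $\mathcal R_0\subset\mathcal R_1$. Choose $e$ so that Laurent expansion at infinity maps $\mathcal R_1$ into $tL$.

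Suppose some $\hat p_j\ne0$. Let $N\ge1$ be maximal such that all $\hat p_j$ lie in $t^NL$. Take $H$ and $\psi$ from Lemma 6.

Compose the expansion map $\mathcal R_1\to M$ with a linear section of $\psi$. The resulting map $\mathcal R_1\to H$ is $L^2$-continuous, since it depends on finitely many Fourier coefficients of $\ell/\vartheta$. By the Riesz representation theorem, it is $\ell\mapsto\ell(u)$ for some $u\in\mathcal L\otimes H$. Thus
$$\psi(\ell(u))=\ell\bmod t^{N+1}L\qquad(\ell\in\mathcal R_1).$$

For $\ell\in\mathcal R_0$ and $s\in S$, this gives
$$\psi\big(\ell((du)_s)\big)=s\cdot(\ell\rho(s))-\ell=0.$$
The functionals in $\mathcal R_0$ include all Fourier coefficients of nonnegative index. So $Pdu$ takes values in $\mathbb C^4\otimes\ker\psi$. The subspace $\ker\psi$ is invariant, and the hermitian form vanishes on it. By (9), $(fu,u)=0$.

On the other hand, $\psi(p_ju)=\hat p_j\bmod t^{N+1}L$ lies in $M_0$. By (14) and Lemma 6,
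$$0=\sum_j\big\|\hat p_j\bmod t^{N+1}L\big\|^2.$$
So all $\hat p_j$ lie in $t^{N+1}L$. This contradicts the maximality of $N$. ∎

### 6.2. A nonzero first variation

The function $\det\rho_z(a_5)=\kappa(k(z))^4$ is not constant. Choose $\zeta\in\mathbb T$ where its derivative is nonzero, and define
$$\beta(\gamma)=\zeta\,\frac{d}{dz}\log\det\rho_z(\gamma)\Big|_{z=\zeta}.$$
This is a homomorphism with $\beta(a_5)\ne0$. It is real-valued because $|\det\rho_z|=1$ on $\mathbb T$. Let $\alpha:\Gamma\to\mathbb R$ be the homomorphism that equals $1$ on $b_5$ and $0$ on the other generators.

From now on $t$ is a real parameter. On $H=\mathbb C^{1\times4}$ define hermitian representations by
$$\pi_t(\gamma)\ell=e^{it\alpha(\gamma)}\ell\rho_\zeta(\gamma)^{-1},\qquad(\ell,\ell')=i\,\ell\,\Omega^{-1}\ell'^*.$$
Identify $\mathbb C^4\otimes H$ with $M_4(\mathbb C)$. Then $[U,U']=i\operatorname{tr}(\Omega U\Omega^{-1}U'^*)$, so
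$$[U,I]=i\operatorname{tr}U,\qquad[I,U]=i\,\overline{\operatorname{tr}U}.\tag{15}$$

For $0<\eta<1$ let $K_\eta(z)=(1-\eta\bar\zeta z)^{-1}$. Let $\varphi_\eta=(1-\eta^2)|K_\eta|^2$ be the Poisson kernel, so that $P\varphi_\eta=K_\eta$. Put $u_\eta=\varphi_\eta I$ and
$$E_\eta=\frac d{dt}\Big|_{t=0}\big(\pi_t(f)u_\eta,u_\eta\big).$$
We compute $\lim_{\eta\to1}E_\eta$ in two ways.

**From the sum of squares.** At $t=0$, the vector $p_ju_\eta$ tends to $\hat p_j(\zeta)$. This is zero by Proposition 7. The $t$-derivative of $p_ju_\eta$ stays bounded. By (14),
$$E_\eta\to0.\tag{16}$$

**From the definition of $f$.** If $\Psi$ is rational without poles on $\mathbb T$, then as $\eta\to1$,
$$P(\varphi_\eta\Psi)=\Psi(\zeta/\eta)K_\eta+O(1-\eta)\quad\text{in }L^2.\tag{17}$$
To see this, write
$$\varphi_\eta(z)=\frac{(1-\eta^2)z}{(1-\eta\bar\zeta z)(z-\eta\zeta)}.$$
The function $\varphi_\eta\cdot(\Psi-\Psi(\zeta/\eta))$ is holomorphic on a fixed annulus $1\le|z|\le r_0$ with $r_0>1$. It is $O(1-\eta)$ on the outer circle. Cauchy's estimates for its coefficients of nonnegative index give (17).

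Put $\Psi_s(z)=\rho_z(s)\rho_\zeta(s)^{-1}$ and $y_s=\zeta\Psi_s'(\zeta)$. Then $\operatorname{tr}y_s=\beta(s)$ and
$$(du_\eta)_s=\varphi_\eta\big(e^{it\alpha(s)}\Psi_s-I\big).$$
Let $x$ and $\dot x$ be the value and the $t$-derivative of $Pdu_\eta$ at $t=0$. Since $\|K_\eta\|=(1-\eta^2)^{-1/2}$, equation (17) yields
$$x_s=(1-\eta)K_\eta y_s+O(1-\eta),\qquad \dot x_s=i\alpha(s)K_\eta I+O\big((1-\eta)^{1/2}\big).$$

Now differentiate (9). The vectors $\Pi K_\eta$ are bounded, so $\Pi x\to0$ while $\Pi\dot x$ is bounded. Hence the contribution of the term containing $\Lambda$ tends to zero. The dependence of $B$ itself on $t$ contributes $O(\|x\|^2)=O(1-\eta)$. Therefore
$$E_\eta=\operatorname{Re}\big(B(\dot x,x)+B(x,\dot x)\big)+o(1).$$
The form $B$ is the integral of pointwise forms $B_z$ that are continuous in $z$. The densities $(1-\eta)|K_\eta|^2$ converge weakly to half the point mass at $\zeta$. Hence
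$$E_\eta\to\tfrac12\operatorname{Re}\big(B_\zeta(i\alpha I,y)+B_\zeta(y,i\alpha I)\big).$$

At $z=\zeta$ and $t=0$, the group acts on $M_4(\mathbb C)$ by conjugation. So the extended cochains satisfy $(i\alpha I)(\gamma)=i\alpha(\gamma)I$ and $\operatorname{tr}y(\gamma)=\beta(\gamma)$. By (15) and (3),
$$\begin{aligned}
B_\zeta(i\alpha I,y)&=-\sum_j\varepsilon_j\alpha(\gamma_j)\beta(\gamma_j')=-\beta(a_5),\\
B_\zeta(y,i\alpha I)&=\sum_j\varepsilon_j\beta(\gamma_j)\alpha(\gamma_j')=-\beta(a_5).
\end{aligned}$$
Thus $E_\eta\to-\beta(a_5)\ne0$, contradicting (16). Together with Proposition 5, this proves:

**Theorem 8.** *For large $\Lambda$, the matrix $f$ over $\mathbb C\Gamma$ is positive and is not a sum of squares.*

## 7. All genera, and scalar elements

Say that $G$ has property (M) if every positive matrix over $\mathbb CG$ is a sum of squares. Parts (a) and (b) below are standard conditional expectation arguments; compare [SS].

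**Lemma 9.**

(a) *Property (M) passes to subgroups.*

(b) *If a finite-index subgroup of $G$ has (M), then so does $G$.*

(c) *If $G$ contains a nonabelian free group and fails (M), then some positive $a\in\mathbb RG$ is not a sum of squares in $\mathbb CG$.*

*Proof.* For $G_0\le G$, let $\mathbb E:\mathbb CG\to\mathbb CG_0$ be restriction of coefficients, applied entrywise to matrices. Let $(t_j)$ be left coset representatives.

(a) A positive matrix over $\mathbb CG_0$ is positive over $\mathbb CG$. If $p=\sum t_jp_j$ with $p_j$ over $\mathbb CG_0$, then $\mathbb E(p^*p)=\sum p_j^*p_j$. So $\mathbb E$ preserves sums of squares.

(b) Let $f$ be positive over $\mathbb CG$. The block matrix with entries $f_{jl}=\mathbb E(t_j^{-1}ft_l)$ is positive over $\mathbb CG_0$, since its value at $\pi$ is the value of $f$ at the induced representation. It is therefore a sum of squares. Hence so is
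$$f=[G:G_0]^{-1}\sum_{j,l}t_jf_{jl}t_l^{-1}.$$

(c) Let $f_0$ be a positive matrix that is not a sum of squares. Its coefficientwise conjugate $\bar f_0$ is also positive. The matrix $f_0\oplus\bar f_0$ is conjugate, by a constant unitary, to a matrix $f\in M_n(\mathbb RG)$. This $f$ is positive and is not a sum of squares.

Choose a free subgroup $G_0\le G$ with basis $g_1,\dots,g_n$. Let $q$ be the column with entries $g_j-1$. The augmentation ideal of $\mathbb CG_0$ is free on these entries, and $\mathbb CG$ is free over $\mathbb CG_0$. Hence
$$0\to(\mathbb CG)^{1\times n}\xrightarrow{\,b\mapsto bq\,}\mathbb CG\to\mathbb C[G/G_0]\to0$$
is exact.

The element $a=q^*fq\in\mathbb RG$ is positive. Suppose $a=\sum p_j^*p_j$. Each entry of $q$ annihilates the basis vector of the trivial coset in $\ell^2(G/G_0)$. So each $p_j$ annihilates it too. By exactness, $p_j=b_jq$ for some rows $b_j$. Then
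$$q^*\Big(f-\sum_jb_j^*b_j\Big)q=0.$$
Apply the injectivity of $b\mapsto bq$, take adjoints, and apply it again to each row. This gives $f=\sum b_j^*b_j$, a contradiction. ∎

**Proof of Theorem A.** By Theorem 8, the group $\Gamma$ fails (M). Any two closed hyperbolic surface groups have isomorphic subgroups of finite index. By Lemma 9(a) and (b), all of them fail (M), and so does every group containing one. Such a group contains a nonabelian free group, so Lemma 9(c) applies. ∎

**Proof of Corollary B.** Finitely generated free groups have (M) by [Mc]; see also [JKLM, Theorem 1.1]. The group $\mathbb Z^2$ has (M) by [DKMV, Theorem 1.1]. By Lemma 9(b), so does every group that contains one of these with finite index.

This covers closed surfaces with $\chi\ge0$ and finitely generated non-cocompact Fuchsian groups. It also covers the case $n=4$ of (3), which is already in [DKMV].

All remaining groups contain a closed hyperbolic surface group, so Theorem A applies. In (3) with $n\ge5$, the group is the reflection group of a compact right-angled hyperbolic $n$-gon. ∎
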